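\documentclass[11pt]{article}

\usepackage{amsmath,amssymb,amsthm,mathtools,bm}
\usepackage{fullpage,booktabs,array}
\usepackage{thmtools,thm-restate}
\usepackage[round]{natbib}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{assumption}{Assumption}

\DeclareMathOperator{\reg}{Reg}
\DeclareMathOperator*{\argmax}{arg\,max}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\vx}{\bm{x}}
\newcommand{\vz}{\bm{z}}
\newcommand{\vu}{\bm{u}}
\newcommand{\vw}{\bm{w}}
\newcommand{\va}{\bm{a}}
\newcommand{\tu}{\tilde{\bm{u}}}
\newcommand{\tU}{\tilde{\bm{U}}}
\newcommand{\LRL}{\texttt{LRL-OFTRL}}

\title{A Simpler Analysis of Near-Optimal No-Regret Learning\\ in General Convex Games}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
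\maketitle

\begin{abstract}
Farina, Anagnostides, Luo, Lee, Kroer, and Sandholm proved that lifted
log-regularized optimistic FTRL gives every player $O(\log T)$ regret in any
smooth convex game. Their analysis relies on local norms and on the
\emph{multiplicative stability} of the iterates. We give a short, self-contained
proof that uses neither. It covers the same algorithm and learning rate, yields
the same bound with a smaller additive constant, and includes the $O(\sqrt T)$
guarantee against adversarial utilities. The main observation is that the
Bregman divergence of the logarithmic regularizer is \emph{scale-invariant}, and
therefore controls the distance between two played strategies however far apart
their lifted versions are. By an independent and equally short argument, we also
show that a different learning rule, which performs one Euclidean projection per
round, removes the factor $\log T$ from the bound.
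\end{abstract}

\section{Introduction}

\emph{Regret} compares the utility collected by a learner with that of the best
fixed strategy. In a repeated game, the largest regret among the players
determines how fast the empirical play approaches a coarse correlated
equilibrium. An adversary can force regret of order $\sqrt T$ over $T$ rounds.
Other learners are more predictable than an adversary, and much better bounds
hold in \emph{self-play}, as was shown for zero-sum games by \citet{DDK11} and
for normal-form games by \citet{SALS15} and \citet{DFG21}.

\citet{FALLKS22} obtained $O(\log T)$ regret in all \emph{convex games}, where
strategy sets are arbitrary convex compact sets and utilities are smooth and
concave. Their algorithm, \LRL, runs optimistic follow the regularized leader on
a truncated cone over the strategy set. It computes a point $\lambda(1,\vx)$ and
plays $\vx$. This lifting makes regret nonnegative, but it creates a difficulty:
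the standard regret analysis controls the movement of $\lambda(1,\vx)$, the other
players are affected by the movement of $\vx$, and $\lambda$ can be arbitrarily
small. Most of the original proof is devoted to this point. It works in local
norms and shows that consecutive iterates have coordinatewise ratios close to
one. This leads to the following question.
\begin{equation}
\parbox{0.8\linewidth}{\centering\itshape Does near-optimal regret in general
convex games follow from elementary convexity, with no local analysis of the
iterates?}\tag{$\clubsuit$}\label{qst}
\end{equation}

\subsection{Our Contributions}

We answer Question~\eqref{qst} with a short proof of the main theorem of
\citet[Theorems 1 and 4]{FALLKS22}.

\begin{theorem}[Detailed version in Theorem~\ref{thm:main}]\label{thm:informal}
In every convex game, self-play under \LRL{} gives each player $O(\log T)$
regret. With a switching rule that is never triggered in self-play, a player
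also has $O(\sqrt T)$ regret against adversarial utilities.
\end{theorem}

The proof rests on one observation. The Bregman divergence of the logarithmic
regularizer does not change when both of its arguments are multiplied by the
same scalar, and neither do the strategies that these arguments represent. Any
two lifted points can thus be scaled up until one of them has $\lambda=1$. In
that position, the triangle inequality shows that the strategies are no farther
apart than the lifted points. Small values of $\lambda$ therefore cause no harm.

The resulting inequality (Lemma~\ref{lem:scale}) holds for \emph{every} pair of
positive lifted points. One telescoping sum then gives a regret bound in the
fixed norms $\ell_1$ and $\ell_\infty$, for \emph{every} learning rate
(Proposition~\ref{prop:rvu}). These two statements replace Propositions 2--3,
Lemmas 1--6, and Corollary 1 of \citet{FALLKS22}. We need no stability estimate,
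no local norms, no self-concordance, and no auxiliary sequence of iterates. The
only result from online learning that we quote is the textbook regret bound for
gradient ascent, which serves as the fallback against an adversary.

Theorem~\ref{thm:informal} concerns a specific algorithm. If one asks only for
\emph{some} strongly uncoupled dynamics with the same guarantee, then the
lifting, the logarithmic regularizer, and the nonnegativity of regret can be
dropped as well. In Section~\ref{sec:constant} we give a projected gradient rule
whose regret in self-play is bounded \emph{independently of $T$}
(Theorem~\ref{thm:constant}). We are not aware of an earlier bound of this kind
for general convex games. Neither proof depends on the other.
Table~\ref{tab} places them among the closest results.

\begin{table}[t]
\centering\small
\begin{tabular}{>{\raggedright\arraybackslash}p{4.3cm}ll>{\raggedright\arraybackslash}p{5.9cm}}
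\textbf{Analysis} & \textbf{Games} & \textbf{Regret} & \textbf{Main tools}\\
\toprule
\citet{FALLKS22} & Convex & $O(nd\log T)$ & Lifting, local norms, multiplicative stability of iterates\\
\midrule
\citet{SPF25b} & Convex & $O(n\log^2 d\log T)$ & Lifting, intrinsic Lipschitzness, multiplicative stability of learning rates\\
\midrule
\citet{SP26} & Finite & $O(\sqrt n\log d)$ & Tailored potential, multiplicative stability, Hellinger distance\\
\midrule
\citet{HL26} & Finite & $O(\sqrt n\log d)$ & Normalized soft regret, second differences of losses\\
\midrule
Theorem~\ref{thm:main} & Convex & $O(nd\log T)$ & Lifting, scale invariance\\
Theorem~\ref{thm:constant} & Convex & $O(nd)$ & Euclidean projection\\
\bottomrule
\end{tabular}
\caption{Individual regret in self-play with $n$ players in dimension $d$. The
dependence on $B$, $L$, and $\|\cX\|_1$ is suppressed.}
\label{tab}
\end{table}

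\subsection{Further Related Work}

Optimistic learning goes back to \citet{CYL12} and \citet{RS13}, and
\citet{SALS15} formulated the \emph{RVU} bounds of which
Proposition~\ref{prop:rvu} is an instance. \citet{AFKLLS22} noticed that an RVU
bound on a nonnegative regret controls the players' path lengths. Our proof of
Theorem~\ref{thm:informal} keeps this plan. From \citet{FALLKS22} we take the
algorithm, the nonnegativity of the lifted regret, the shift of the comparator,
and the use of a switching rule. Telescoping optimistic FTRL along its own
iterates is a standard technique \citep[see][]{Ora19}. Closing the argument with
an extremal player instead of a sum over players is also done by \citet{HL26}.

The closest alternative analysis is \emph{Cautious Optimism}
\citep{SPF25a,SPF25b}. It interprets $\lambda$ as a learning rate, contains
\LRL{} as a special case, and improves the dependence on the dimension by using
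other regularizers. It also derives regret bounds from the curvature of a lifted
regularizer, and it proves along the way that consecutive values of $\lambda$
are multiplicatively close. Lemma~\ref{lem:scale} shows that \LRL{} needs no
such step. Horizon-independent regret in \emph{finite} games was recently
obtained by \citet{LFO26}, \citet{ALM26}, \citet{SP26}, \citet{Ha26}, and
\citet{HL26}. Several of these algorithms extend to $0/1$-polyhedral games by
kernelization.

The rule of Section~\ref{sec:constant} combines known ideas. Taking a projected
step from a running average of past iterates is the form of the golden ratio
algorithm of \citet{Mal20}, where the averaging weight is fixed. \citet{HACM22}
use separate rates for the optimistic step and the update step in games with
noisy feedback. Step sizes driven by accumulated squared norms are familiar from
AdaGrad \citep{DHS11}. Slowing down a player who is doing well is the principle
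of Cautious Optimism. Closest in spirit is the algorithm of \citet{SP26}, which
applies an optimistic correction of fixed strength to a slowly changing base
strategy on the simplex.

\section{No-Regret Learning and Convex Games}

\paragraph{Notation} Subscripts index players, superscripts index rounds, and
$\vx[r]$ is the $r$-th coordinate of $\vx$. A vector is \emph{positive} if all
of its coordinates are strictly positive. We write $[s]^+=\max\{s,0\}$.

\subsection{Convex Games}

Each of $n$ players has a nonempty convex compact strategy set
$\cX_i\subseteq\mathbb{R}^{d_i}$, with $d_i\le d$, and a continuously
differentiable utility function $u_i:\prod_j\cX_j\to\mathbb{R}$. Our hypotheses
are those of \citet{FALLKS22}.

\begin{assumption}[Convex games]\label{ass}
Each $u_i$ is concave in $\vx_i$, and there are $B,L>0$ such that for all
players $i$ and profiles $\vx,\vx'$,
\[
\|\nabla_{\vx_i}u_i(\vx)\|_\infty\le B,\qquad
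\|\nabla_{\vx_i}u_i(\vx)-\nabla_{\vx_i}u_i(\vx')\|_\infty
\le L\sum_{j=1}^n\|\vx_j-\vx'_j\|_1 .
\]
\end{assumption}

\subsection{Online Learning and Regret}

In round $t$, player $i$ chooses $\vx_i^{(t)}\in\cX_i$ and then observes a
vector $\vu_i^{(t)}$. In self-play,
$\vu_i^{(t)}=\nabla_{\vx_i}u_i(\vx^{(t)})$. In the adversarial regime,
$\vu_i^{(t)}$ is arbitrary subject to $\|\vu_i^{(t)}\|_\infty\le B$. The
player's regret is
\[
\reg_i^T=\max_{\vx^*\in\cX_i}\sum_{t=1}^T
\langle\vu_i^{(t)},\vx^*-\vx_i^{(t)}\rangle .
\]
By concavity, this quantity bounds the regret measured with $u_i$ itself. Both
algorithms below are \emph{strongly uncoupled}: apart from the scalar parameters
used for tuning, a player uses only its own strategy set and observations, and
it stores a constant number of vectors.

\section{Near-Optimal Regret without Multiplicative Stability}

This section states the steps of the analysis. Appendix~\ref{app} proves each of
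them in full.

\subsection{Setup}

As in \citet{FALLKS22}, we translate the strategy sets into the nonnegative
orthant and delete coordinates that vanish identically. By convexity, each
$\cX_i$ then contains a positive point. Let
$\|\cX\|_1=\max_i\max_{\vx\in\cX_i}\|\vx\|_1$. When discussing a single player,
we drop the subscript $i$. The \emph{lifted set} and the \emph{logarithmic
regularizer} are
\[
\tilde\cX=\{\lambda(1,\vx):\lambda\in[0,1],\ \vx\in\cX\},\qquad
\cR(\vz)=-\sum_r\log\vz[r],
\]
with $\cR(\vz)=+\infty$ if a coordinate of $\vz$ vanishes. The set $\tilde\cX$
is compact and convex. For positive $\vz,\vz'$, the Bregman divergence of $\cR$
is
\begin{equation}\label{eq:breg}
D(\vz'\,\|\,\vz)=\cR(\vz')-\cR(\vz)-\langle\nabla\cR(\vz),\vz'-\vz\rangle
=\sum_r\left(\frac{\vz'[r]}{\vz[r]}-1-\log\frac{\vz'[r]}{\vz[r]}\right).
\end{equation}

\subsection{Overview of the Algorithm}

Define the lifted utilities and their partial sums by
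\[
\tu^{(0)}=\bm 0,\qquad
\tu^{(t)}=\bigl(-\langle\vu^{(t)},\vx^{(t)}\rangle,\ \vu^{(t)}\bigr),\qquad
\tU^{(t)}=\sum_{s<t}\tu^{(s)} .
\]
In round $t$, \LRL{} with learning rate $\eta>0$ computes
\begin{equation}\label{eq:alg}
\vz^{(t)}=\lambda^{(t)}(1,\vx^{(t)})
=\argmax_{\vz\in\tilde\cX}
\left\{\eta\langle\tU^{(t)}+\tu^{(t-1)},\vz\rangle-\cR(\vz)\right\}
\end{equation}
and plays $\vx^{(t)}$. The objective is upper semicontinuous, finite exactly at
the positive points, and strictly concave there. Hence the maximizer exists and
is unique and positive.

\paragraph{Normalization} Dividing all strategies by $\|\cX\|_1$ multiplies the
gradients by $\|\cX\|_1$. This preserves regrets, changes the objective in
\eqref{eq:alg} only by an additive constant, and replaces $B$ and $L$ by
$B\|\cX\|_1$ and $L\|\cX\|_1^2$. \emph{From now on we assume $\|\cX\|_1=1$},
except in the statements of Theorems~\ref{thm:main} and~\ref{thm:constant}.

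\medskip
The definition of $\tu^{(t)}$ gives
$\langle\tu^{(t)},\lambda(1,\vx)\rangle=\lambda\langle\vu^{(t)},\vx-\vx^{(t)}\rangle$.
Consequently,
\begin{equation}\label{eq:facts}
\langle\tu^{(t)},\vz^{(t)}\rangle=0,\qquad
\max_{\vz\in\tilde\cX}|\langle\tu^{(t)},\vz\rangle|\le2B,\qquad
\max_{\vz\in\tilde\cX}\langle\tU^{(T+1)},\vz\rangle=[\reg^T]^+ .
\end{equation}

\subsection{Regret Analysis}

Our key lemma says that the divergence controls distances in the lifted space
and in the original space at once. It makes no reference to the algorithm.

\begin{restatable}{lemma}{lemscale}\label{lem:scale}
For all positive points $\vz=\lambda(1,\vx)$ and $\vz'=\lambda'(1,\vx')$ of
$\tilde\cX$,
\[
D(\vz'\,\|\,\vz)\ge\tfrac14\|\vz'-\vz\|_1^2
\qquad\text{and}\qquad
D(\vz'\,\|\,\vz)\ge\tfrac14\|\vx'-\vx\|_1^2 .
\]
\end{restatable}

The first inequality is ordinary strong convexity, and the second follows from
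it by rescaling. Each step of optimistic FTRL produces one negative divergence
term. We spend half of it on the prediction error, using the first inequality,
and keep the other half in the form given by the second.

\begin{restatable}[RVU bound]{proposition}{proprvu}\label{prop:rvu}
For every $\eta>0$, every $T\ge1$, and all utilities with
$\|\vu^{(t)}\|_\infty\le B$, \LRL{} satisfies $[\reg^T]^+\le C^T$, where
\[
C^T\coloneqq4B+\frac{(d+1)\log T}{\eta}
+2\eta\sum_{t=1}^T\|\tu^{(t)}-\tu^{(t-1)}\|_\infty^2
-\frac1{8\eta}\sum_{t=1}^{T-1}\|\vx^{(t+1)}-\vx^{(t)}\|_1^2 .
\]
\end{restatable}

\subsection{Main Result}

In self-play, smoothness bounds the positive sum in $C^T$ by the movement of the
players. For the player who moves the most, the negative sum outweighs it. Since
$C^T\ge0$, even that player cannot move much, and the theorem follows.

\begin{restatable}[Detailed version of Theorem~\ref{thm:informal}]{theorem}{thmmain}\label{thm:main}
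Under Assumption~\ref{ass}, let all players run \LRL{} with a learning rate
$0<\eta\le\frac{1}{6(nL\|\cX\|_1^2+B\|\cX\|_1)}$. Then, for every player $i$ and
every $T\ge1$,
\[
\reg_i^T\le10B\|\cX\|_1+\frac{2(d+1)\log T}{\eta}.
\]
In particular,
$\eta=\min\bigl\{\frac1{256B\|\cX\|_1},\frac1{128nL\|\cX\|_1^2}\bigr\}$ gives
\[
\reg_i^T\le10B\|\cX\|_1
+256(d+1)\max\bigl\{nL\|\cX\|_1^2,\ 2B\|\cX\|_1\bigr\}\log T .
\]
Moreover, a switching rule that is never triggered in self-play ensures
$\reg_i^T=O(\sqrt T)$ against adversarial utilities.
\end{restatable}

The second display is the bound of \citet[Theorem 4]{FALLKS22}, at their
learning rate, with $10$ in place of $12$. Like their theorem, ours concerns the
exact iterates \eqref{eq:alg}. We do not revisit their separate results on
solving \eqref{eq:alg} approximately.

\subsection{Constant Regret with One Projection per Round}\label{sec:constant}

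We now allow the algorithm to change. Nothing in this subsection is needed for
Theorem~\ref{thm:main}. Let $\Pi$ be the Euclidean projection onto $\cX$. The
player keeps an \emph{anchor} $\vw^{(t)}$ with a \emph{mass} $m^{(t)}$, starting
from any $\vw^{(1)}=\vx^{(1)}\in\cX$ and $m^{(0)}=2$. After playing $\vx^{(t)}$
and observing $\vu^{(t)}$, it sets
\begin{equation}\label{eq:anchor}
\begin{aligned}
\vx^{(t+1)}&=\Pi\bigl(\vw^{(t)}+\eta\vu^{(t)}\bigr), &\qquad
\va^{(t)}&=\vx^{(t+1)}-\vw^{(t)},\\
m^{(t)}&=m^{(t-1)}+\tfrac12\|\va^{(t)}\|_2^2, &
\vw^{(t+1)}&=\vw^{(t)}+\va^{(t)}/m^{(t)} .
\end{aligned}
\end{equation}
The new anchor is a convex combination of $\vw^{(t)}$ and $\vx^{(t+1)}$, so it
lies in $\cX$. The mass grows fast enough that the squared steps of the anchor
sum to at most one, whatever the utilities are. A heavy anchor learns slowly,
but the regret this causes is repaid by playing one gradient step ahead of it.

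\begin{restatable}{proposition}{propanchor}\label{prop:anchor}
Run \eqref{eq:anchor} with any $\eta>0$ on any utilities. With
$\vu^{(0)}=\bm0$, let
\[
p=\Bigl(\sum_{t=1}^T\|\vx^{(t+1)}-\vx^{(t)}\|_2^2\Bigr)^{1/2},\qquad
v=\eta\Bigl(\sum_{t=1}^T\|\vu^{(t)}-\vu^{(t-1)}\|_2^2\Bigr)^{1/2}.
\]
Then $p\le1+v$ and $\eta\reg^T\le2+p^2+vp$.
\end{restatable}

In self-play with a small learning rate, the first inequality bounds all path
lengths by itself. The sign of the regret plays no role.

\begin{restatable}{theorem}{thmconstant}\label{thm:constant}
Under Assumption~\ref{ass}, let all players run \eqref{eq:anchor} on the
normalized game with $\eta=\frac1{2d(nL\|\cX\|_1^2+B\|\cX\|_1)}$. Then, for
every player $i$ and every $T\ge1$,
\[
\reg_i^T\le16d\bigl(nL\|\cX\|_1^2+B\|\cX\|_1\bigr).
\]
Moreover, a switching rule that is never triggered in self-play ensures
$\reg_i^T=O(\sqrt T)$ against adversarial utilities.
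\end{restatable}

This is smaller than the bound of \citet{FALLKS22} for every $T\ge2$. For $T=1$
their bound holds for any algorithm, because $\reg_i^1\le2B\|\cX\|_1$.

\section{Conclusions}

The logarithmic regret of \LRL{} follows from strong convexity, scale
invariance, and one telescoping sum. A projected gradient step from an
increasingly heavy anchor gives constant regret by an equally elementary
argument. Both bounds are linear in the dimension. It would be interesting to
find a non-Euclidean version of \eqref{eq:anchor} that stays independent of the
horizon and attains the polylogarithmic dependence on $d$ of \citet{SPF25b}.

\appendix

\section{Omitted Proofs}\label{app}

Each statement is repeated before its proof. All proofs use the normalization
$\|\cX\|_1=1$.

\subsection{Scale Invariance of the Logarithmic Regularizer}

\lemscale*

\begin{proof}
By Taylor's theorem there is a point $\bm\xi\in\tilde\cX$ on the segment between
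$\vz$ and $\vz'$ such that
\[
D(\vz'\,\|\,\vz)=\frac12\sum_r\frac{(\vz'[r]-\vz[r])^2}{\bm\xi[r]^2}
\ge\frac{\|\vz'-\vz\|_1^2}{2\|\bm\xi\|_2^2}
\ge\frac14\|\vz'-\vz\|_1^2 .
\]
Here we used Cauchy--Schwarz and $\|\bm\xi\|_2^2\le1+\|\cX\|_1^2=2$.

For the second inequality, divide both $\vz$ and $\vz'$ by
$\max\{\lambda,\lambda'\}$. The points stay in $\tilde\cX$, the strategies
$\vx,\vx'$ do not change, and by \eqref{eq:breg} neither does the divergence. So
we may assume $\max\{\lambda,\lambda'\}=1$. If $\lambda'=1$, then
\[
\|\vx'-\vx\|_1\le\|\vx'-\lambda\vx\|_1+(1-\lambda)=\|\vz'-\vz\|_1 ,
\]
and the case $\lambda=1$ is symmetric. Now apply the first inequality.
\end{proof}

\subsection{The RVU Bound}

\proprvu*

\begin{proof}
Let $G_t(\vz)=\eta\langle\tU^{(t)},\vz\rangle-\cR(\vz)$. For every positive
$\vz=\lambda(1,\vx)\in\tilde\cX$, first-order optimality of $\vz^{(t)}$ in
\eqref{eq:alg} gives
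\[
G_t(\vz)-G_t(\vz^{(t)})
\le-\eta\langle\tu^{(t-1)},\vz-\vz^{(t)}\rangle-D(\vz\,\|\,\vz^{(t)}).
\]
Add $\eta\langle\tu^{(t)},\vz\rangle$ to both sides. Since
$\langle\tu^{(t)},\vz^{(t)}\rangle=0$,
\begin{align}
G_{t+1}(\vz)-G_t(\vz^{(t)})
&\le\eta\langle\tu^{(t)}-\tu^{(t-1)},\vz-\vz^{(t)}\rangle-D(\vz\,\|\,\vz^{(t)})\notag\\
&\le2\eta^2\|\tu^{(t)}-\tu^{(t-1)}\|_\infty^2-\tfrac18\|\vx-\vx^{(t)}\|_1^2 .
\label{eq:step}
\end{align}
The last step uses H\"older's inequality, $ab\le2a^2+b^2/8$, and the bound
$D(\vz\,\|\,\vz^{(t)})\ge\frac18\|\vz-\vz^{(t)}\|_1^2+\frac18\|\vx-\vx^{(t)}\|_1^2$
from Lemma~\ref{lem:scale}.

Let $\vz^*$ maximize $\langle\tU^{(T+1)},\cdot\rangle$ over $\tilde\cX$, and put
$\bar\vz=(1-\frac1T)\vz^*+\frac1T\vz^{(1)}$. Sum \eqref{eq:step} over
$t=1,\dots,T$, taking $\vz=\vz^{(t+1)}$ for $t<T$ and $\vz=\bar\vz$ for $t=T$.
The left side telescopes to $G_{T+1}(\bar\vz)-G_1(\vz^{(1)})$, so
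\[
\eta\langle\tU^{(T+1)},\bar\vz\rangle
\le\cR(\bar\vz)-\cR(\vz^{(1)})
+2\eta^2\sum_{t=1}^T\|\tu^{(t)}-\tu^{(t-1)}\|_\infty^2
-\frac18\sum_{t=1}^{T-1}\|\vx^{(t+1)}-\vx^{(t)}\|_1^2 .
\]
By \eqref{eq:facts},
$\langle\tU^{(T+1)},\bar\vz\rangle
=[\reg^T]^+-\frac1T\langle\tU^{(T+1)},\vz^*-\vz^{(1)}\rangle\ge[\reg^T]^+-4B$.
Also $\bar\vz\ge\vz^{(1)}/T$ coordinatewise, so
$\cR(\bar\vz)-\cR(\vz^{(1)})\le(d+1)\log T$. Dividing by $\eta$ gives the claim.
\end{proof}

\subsection{Main Result: Proof of Theorem~\ref{thm:main}}

\thmmain*

\begin{proof}
Let $P_i=\sum_{t=1}^{T-1}\|\vx_i^{(t+1)}-\vx_i^{(t)}\|_1^2$ and $P=\max_iP_i$.
We have $\|\tu_i^{(1)}\|_\infty\le B$. For $t\ge2$, the definition of
$\tu_i^{(t)}$ and Assumption~\ref{ass} give
\begin{align*}
\|\tu_i^{(t)}-\tu_i^{(t-1)}\|_\infty
&\le\|\vu_i^{(t)}-\vu_i^{(t-1)}\|_\infty+B\|\vx_i^{(t)}-\vx_i^{(t-1)}\|_1\\
&\le L\sum_{j=1}^n\|\vx_j^{(t)}-\vx_j^{(t-1)}\|_1+B\|\vx_i^{(t)}-\vx_i^{(t-1)}\|_1 .
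\end{align*}
By Minkowski's inequality,
$\sum_{t=1}^T\|\tu_i^{(t)}-\tu_i^{(t-1)}\|_\infty^2\le B^2+(nL+B)^2P$. Put
$K_T=5B+(d+1)\log T/\eta$. Since $\eta(nL+B)\le\frac16$, we have
$2\eta B^2\le B$ and $2\eta(nL+B)^2\le\frac1{16\eta}$, so
Proposition~\ref{prop:rvu} yields
\[
0\le[\reg_i^T]^+\le C_i^T\le K_T+\frac{P}{16\eta}-\frac{P_i}{8\eta}
\qquad\text{for every player }i.
\]
Choosing a player with $P_i=P$ shows that $\frac P{16\eta}\le K_T$. Hence
$\reg_i^T\le C_i^T\le2K_T$ for every $i$, which is the first bound. The learning
rate $\eta=\min\{\frac1{256B},\frac1{128nL}\}$ satisfies
$\eta(nL+B)\le\frac3{256}$ and $2/\eta=256\max\{nL,2B\}$, which gives the second.

For the adversarial guarantee, the player maintains $C^t$, which depends only on
its own strategies and observations. After the first round $\tau$ with
$C^\tau>2K_\tau$, it switches permanently to online gradient ascent. We have
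just shown that this never happens in self-play. Against arbitrary utilities,
Proposition~\ref{prop:rvu} gives $\reg^t\le2K_t$ for all $t<\tau$, and round
$\tau$ adds at most $2B$. On a convex compact set of Euclidean diameter at most
$\Delta$, with utilities of Euclidean norm at most $G$, projected online
gradient ascent with step sizes $\Delta/(G\sqrt s)$, $s=1,2,\dots$, has regret
at most $\frac32G\Delta\sqrt T$ over $T$ rounds
(\citealp{Zin03}; \citealp[Theorem 3.1]{Haz16}). We take $\Delta=2$ and
$G=B\sqrt d$. Regret is subadditive over consecutive blocks of rounds, so
$\reg^T\le2K_T+2B+3B\sqrt{dT}=O(\sqrt T)$.
\end{proof}

\subsection{Constant Regret: Proof of Theorem~\ref{thm:constant}}

In this subsection $\|\cdot\|$ is the Euclidean norm. Strategies are
nonnegative, so $\|\vx-\vx'\|^2\le\|\vx\|^2+\|\vx'\|^2\le2$ for all
$\vx,\vx'\in\cX$.

\propanchor*

\begin{proof}
Set $\vw^{(0)}=\vx^{(1)}$ and $\va^{(0)}=\bm0$, so that the first line of
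\eqref{eq:anchor} also holds for $t=0$. The anchor satisfies
\[
\sum_{t\ge1}\|\vw^{(t+1)}-\vw^{(t)}\|^2
=\sum_{t\ge1}\frac{2(m^{(t)}-m^{(t-1)})}{(m^{(t)})^2}
\le\sum_{t\ge1}\Bigl(\frac2{m^{(t-1)}}-\frac2{m^{(t)}}\Bigr)\le1 .
\]
Since $\Pi$ is nonexpansive,
$\|\vx^{(t+1)}-\vx^{(t)}\|\le\|\vw^{(t)}-\vw^{(t-1)}\|+\eta\|\vu^{(t)}-\vu^{(t-1)}\|$.
Minkowski's inequality now gives $p\le1+v$.

Next, fix $\vx^*\in\cX$ and let $A=\sum_{t=1}^T\|\va^{(t)}\|^2$. The optimality
condition for the projection reads
$\eta\langle\vu^{(t)},\vx-\vx^{(t+1)}\rangle\le\langle\va^{(t)},\vx-\vx^{(t+1)}\rangle$
for all $\vx\in\cX$. Apply it at time $t$ with $\vx=\vx^*$ and at time $t-1$
with $\vx=\vx^{(t+1)}$ to obtain
\begin{equation}\label{eq:proj}
\begin{aligned}
\eta\langle\vu^{(t)},\vx^*-\vx^{(t)}\rangle
\le{}&\langle\va^{(t)},\vx^*-\vw^{(t)}\rangle-\|\va^{(t)}\|^2\\
&+\bigl\langle\va^{(t-1)}+\eta(\vu^{(t)}-\vu^{(t-1)}),\ \vx^{(t+1)}-\vx^{(t)}\bigr\rangle .
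\end{aligned}
\end{equation}
Let $\delta_t=\|\vx^*-\vw^{(t)}\|^2\in[0,2]$. Expanding $\delta_{t+1}$ and
summing by parts, with $m^{(t)}\ge2$ nondecreasing, gives
\[
\sum_{t=1}^T\langle\va^{(t)},\vx^*-\vw^{(t)}\rangle
=\sum_{t=1}^T\Bigl(\frac{m^{(t)}}2(\delta_t-\delta_{t+1})
+\frac{\|\va^{(t)}\|^2}{2m^{(t)}}\Bigr)
\le m^{(T)}+\frac A4=2+\frac{3A}4 .
\]
Summing \eqref{eq:proj} over $t$ and applying Cauchy--Schwarz to its last term,
we conclude that
\[
\eta\reg^T\le2-\frac A4+(\sqrt A+v)\,p\le2+p^2+vp.\qedhere
\]
\end{proof}

\thmconstant*

\begin{proof}
Let $p_i,v_i$ be the quantities of Proposition~\ref{prop:anchor} for player $i$,
and let $\bar v=\max_iv_i$. Assumption~\ref{ass} gives $\|\vu_i^{(1)}\|\le dB$
and
$\|\vu_i^{(t)}-\vu_i^{(t-1)}\|\le dL\sum_j\|\vx_j^{(t)}-\vx_j^{(t-1)}\|$ for
$t\ge2$. By Minkowski's inequality and $p_j\le1+\bar v$,
\[
\bar v\le\eta d\Bigl(B+L\sum_{j=1}^np_j\Bigr)
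\le\eta d(B+nL)(1+\bar v)=\frac{1+\bar v}2 .
\]
Thus $\bar v\le1$ and $p_i\le2$, so
$\reg_i^T\le(2+p_i^2+v_ip_i)/\eta\le8/\eta=16d(nL+B)$. For the adversarial
guarantee, use the switching rule from the proof of Theorem~\ref{thm:main}, with
$(2+p^2+vp)/\eta$ in place of $C^t$ and $8/\eta$ in place of $2K_t$.
\end{proof}

\end{document}
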